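# A short proof of a (2+ε)-approximation for weighted Nash social welfare with submodular valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feng, Hu, Li and Zhang gave a randomized $(233+\varepsilon)$-approximation for weighted Nash social welfare with monotone submodular valuations. We give an elementary proof of a stronger theorem: a deterministic ascending auction with two rules is a $(2+\varepsilon)$-approximation. The analysis rests on two invariants, which give both the ratio and the running time. The best previous ratio was $3.56+\varepsilon$.

## 1. Introduction

There are $n$ agents and a set $M$ of $m\ge 1$ indivisible items. Agent $i$ has a weight $w_i>0$, with $\sum_i w_i=1$. It also has a nonnegative monotone submodular valuation $v_i$ on the subsets of $M$, given by a value oracle. An *allocation* $A=(A_1,\dots,A_n)$ consists of disjoint subsets of $M$. Its weighted Nash social welfare is
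$$\mathrm{NSW}(A)=\prod_i v_i(A_i)^{w_i}.$$
Let $\mathrm{OPT}$ be the maximum over all allocations. By monotonicity, leftover items can be handed out arbitrarily if a partition of $M$ is required. Weights and oracle answers are rationals of at most $b$ bits, and the input size is measured by $n$, $m$ and $b$.

### Previous results

Feng, Hu, Li and Zhang [1] gave the first constant-factor approximation, a randomized $(233+\varepsilon)$-approximation. They solve a configuration LP by the ellipsoid method, using submodular maximization under a knapsack constraint as the separation oracle. They round the solution along cycles and paths of a multigraph. Their analysis uses multilinear and concave extensions and a concentration bound for pipage rounding.

Bei, Feng, Hu, Li and Zhang [2] refined this method to a randomized $(3.56+\varepsilon)$-approximation that runs in polynomial time for each fixed $\varepsilon$. Their analysis is partly computer-assisted. They also showed that the integrality gap of the LP lies between $2^{\ln 2}\approx1.617$ and $3.45$. To our knowledge, [1] and [2] are the only previous proofs of a constant ratio for arbitrary weights; see the November 2026 account in [3].

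For equal weights, Li and Vondrák [4] gave the first constant ratio. Simpler algorithms achieve $4+\varepsilon$ by matching and local search [5], and $5$ by cycle cancellation [6]. For general weights, the polynomial-time guarantee of [5] is $O(n\max_i w_i)$. Any constant ratio below $e/(e-1)$ is NP-hard to achieve, even for equal weights [7].

### What is new

**Theorem.** *For every $\varepsilon\in(0,1]$, a deterministic algorithm finds an allocation $A$ with*
$$\mathrm{OPT}\le 2e^{\varepsilon}\,\mathrm{NSW}(A).$$
*It uses only value queries and runs in time polynomial in the input size and $1/\varepsilon$.*

Since $2e^{\varepsilon/4}\le 2+\varepsilon$, rescaling $\varepsilon$ gives a $(2+\varepsilon)$-approximation. This contains the main theorem of [1] and improves the ratio of [2].

The whole proof is in Sections 2–4 and relies on no outside result. It uses no linear program, matching algorithm, rounding or probability. As a by-product, Section 5 lowers the upper bound on the integrality gap from $3.45$ to $2$.

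### The idea and its sources

Each agent has a *level* that only falls, and each item has a *price* that only rises. An agent whose bundle is worth less than half its level tries to buy another item. It bids with a utility that is linear below the level and logarithmic above it. If no item is worth its price, the agent lowers its level. At that moment, the prices certify that every bundle much better than the level is expensive. Prices never fall, so the certificate stays valid until the end.

Auctions with small price increments go back to Kelso and Crawford [8], among others. Charging submodular bidders their marginal values, and the argument for invariant (a) below, come from work on utilitarian welfare by Lehmann, Lehmann and Nisan [9] and by Fu, Kleinberg and Lavi [10]. Prices have been used for Nash welfare in [5, 11, 12, 13]. The linear-then-logarithmic function appears, applied to single items, in the convex program of Feng, Hu and Li [14] for additive valuations. That program extends the spending-restricted relaxation of Cole and Gkatzelis [11]. We apply the function to whole bundles and let the auction find the levels.

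## 2. The auction

For a set function $f$, write $f(j\mid S)=f(S\cup\{j\})-f(S)$. A monotone $f$ is submodular exactly when $f(j\mid T)\ge f(j\mid S)$ for all $j$ and all $T\subseteq S$. For such an $f$, adding the items of $S$ to a set $B$ one at a time gives
$$f(S)\le f(B\cup S)\le f(B)+\sum_{j\in S}f(j\mid B). \tag{1}$$

If some $v_i(M)=0$, every allocation is optimal. Otherwise, scale the valuations so that $v_i(M)=1/2$ for all $i$. This does not affect approximation ratios. We may assume that $1/\varepsilon$ is an integer. Put
$$\eta=\frac{\varepsilon}{2(m+n)}\le\frac14,\qquad\qquad g(x)=\begin{cases}x,&0\le x\le 1,\\ 1+\ln x,&x> 1.\end{cases}$$
The function $g$ is increasing and concave, since $g'(x)=\min\{1,1/x\}$. With the convention $\ln 0=-\infty$, we have
$$1+\ln x\;\le\; g(x)\;\le\;\tfrac12+\ln\max\{1,2x\}. \tag{2}$$
The left inequality follows from $1+\ln x\le x$. The right one is clear for $x\le 1/2$, and it persists for larger $x$ because $g'(x)\le 1/x$.

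The auction maintains disjoint bundles $A_i$, levels $h_i>0$ and item prices $p_j\ge 0$. Write $p(S)=\sum_{j\in S}p_j$. Using the current level, define
$$f_i(S)=w_i\,g\!\left(\frac{v_i(S)}{h_i}\right).$$
This function is nonnegative and monotone. To see that it is submodular, write $f_i(j\mid S)=w_i\big(g(x+d)-g(x)\big)$, where $x=v_i(S)/h_i$ and $d=v_i(j\mid S)/h_i$. Enlarging $S$ can only raise $x$ and lower $d$, and neither change increases $g(x+d)-g(x)$.

Call agent $i$ **hungry** if $v_i(A_i)<h_i/2$.

> **Auction.** Start with $A_i=\emptyset$ and $h_i=1$ for every agent, and $p_j=0$ for every item. While some agent $i$ is hungry, apply one of these rules.
>
> **Bid.** If some item $j$ has $f_i(j\mid A_i)\ge p_j+\eta$, move $j$ into $A_i$, taking it from its holder if it has one. Raise $p_j$ by $\eta$.
>
> **Lower.** If every item $j$ has $f_i(j\mid A_i)\le p_j+2\eta$, divide $h_i$ by $(1+\eta)^{\lceil 1/w_i\rceil}$.
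>
> When no agent is hungry, output $A$.

At least one rule always applies to a hungry agent. If both apply, either may be used; the overlap lets us compute logarithms only approximately. Since $1\le w_i\lceil 1/w_i\rceil\le2$ and $\eta/2\le\ln(1+\eta)\le\eta$,
$$\text{a Lower step raises } w_i\ln(1/h_i) \text{ by at least } \eta/2 \text{ and at most } 2\eta. \tag{3}$$

## 3. The approximation ratio

**Lemma 1.** *At all times, every agent $i$ satisfies:*

*(a) $p(T)\le f_i(T)$ for every $T\subseteq A_i$.*

*(b) $w_i\ln\dfrac{v_i(S)}{h_i}\le p(S)-\dfrac{w_i}{2}+2\eta\,(|S|+1)$ for every $S\subseteq M$.*

*Proof.* (a) This holds initially, and lowering $h_i$ can only increase $f_i$. Suppose that $i$ bids for $j$ while holding $A_i$. Then $j\notin A_i$, since its marginal value is positive. For every $T\subseteq A_i$, the new price of $j$ is at most $f_i(j\mid A_i)\le f_i(j\mid T)$. So, at the new prices,
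$$p(T\cup\{j\})\le f_i(T)+f_i(j\mid T)=f_i(T\cup\{j\}).$$
No other price changes. The other bundles can only shrink, and none of them now contains $j$.

(b) This holds initially, because $\ln v_i(S)\le-\ln 2<-1/2$. Prices only rise, so we need only check the steps that lower $h_i$. Just before such a step, $i$ is hungry, so $f_i(A_i)<w_i/2$. By (2), (1) and the condition of the Lower rule,
$$w_i+w_i\ln\frac{v_i(S)}{h_i}\;\le\; f_i(S)\;\le\; f_i(A_i)+\sum_{j\in S}f_i(j\mid A_i)\;\le\;\frac{w_i}{2}+p(S)+2\eta|S|.$$
By (3), the step raises the left side by at most $2\eta$. ∎

**Lemma 2.** *Let $u_i=\max\{h_i,\,2v_i(A_i)\}$. At all times,*
$$\mathrm{OPT}\le e^{\varepsilon}\prod_i u_i^{w_i}.$$

*Proof.* An item that has received a bid always has a holder, and all other items have price $0$. So Lemma 1(a) and (2) give
$$p(M)=\sum_i p(A_i)\le\sum_i f_i(A_i)\le\frac12+\sum_i w_i\ln\frac{u_i}{h_i}. \tag{4}$$
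Let $(O_1,\dots,O_n)$ be an optimal allocation. Sum Lemma 1(b) over the agents with $S=O_i$, and use $2\eta(m+n)=\varepsilon$ and then (4):
$$\sum_i w_i\ln\frac{v_i(O_i)}{h_i}\;\le\; p(M)-\frac12+\varepsilon\;\le\;\sum_i w_i\ln\frac{u_i}{h_i}+\varepsilon.$$
Add $\sum_i w_i\ln h_i$ to both sides and exponentiate. ∎

When the auction stops, no agent is hungry, so $u_i=2v_i(A_i)$ for all $i$. Lemma 2 then reads $\mathrm{OPT}\le 2e^{\varepsilon}\,\mathrm{NSW}(A)$.

## 4. The running time

Let $\mu$ be the smallest positive number among the values $v_i(S)$ with $|S|\le 1$, over all agents. By (1) with $B=\emptyset$, every set of positive value has a subset of positive value and size at most one. Hence every positive value $v_i(S)$ is at least $\mu$. Put $L=2+\lceil\log_2(1/\mu)\rceil$. Then $L=O(b)$ and $\ln(1/\mu)\le L-2$.

**Lemma 3.** *If $\mathrm{OPT}>0$, the auction stops within $3nL/\eta$ steps.*

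*Proof.* We have $\mathrm{OPT}\ge\mu$, and all the numbers $u_1,\dots,u_n$ are at most $1$. If $i$ is hungry, then $u_i=h_i$, so Lemma 2 gives $\mu\le e^{\varepsilon}h_i^{w_i}$. Thus $w_i\ln(1/h_i)\le L-1$ whenever $i$ is hungry. Only hungry agents lower their levels, so by (3),
$$w_i\ln(1/h_i)\le L-\tfrac12\qquad\text{for all $i$, at all times.}$$
By (3) again, there are at most $2nL/\eta$ Lower steps. By (4), we always have $p(M)\le\frac12+n(L-\frac12)\le nL$. Each Bid step raises $p(M)$ by $\eta$, so there are at most $nL/\eta$ Bid steps. ∎

We therefore run the auction for at most $3nL/\eta=O\big(n(m+n)b/\varepsilon\big)$ steps. If it has not stopped by then, $\mathrm{OPT}=0$ and the current allocation is optimal. Each step uses $O(m+n)$ value queries.

It remains to check that each step takes polynomially many bit operations. Prices are integer multiples of $\eta$. We store the level $h_i=(1+\eta)^{-k_i}$ by the integer $k_i$, which has polynomially many bits. There are two cases.

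- If $k_i\le 2L/\eta$, then $h_i$ is a rational of polynomial length.
- If $k_i>2L/\eta$, then $h_i<e^{-L}<\mu$, so each $v_i(S)$ is either $0$ or larger than $h_i$.

In both cases we can decide exactly whether $i$ is hungry and which branch of $g$ applies. On the linear branch we compute $f_i(S)$ exactly. On the logarithmic branch,
$$f_i(S)=w_i\big(1+\ln v_i(S)+k_i\ln(1+\eta)\big),$$
which we can compute to within $\eta/4$ in polynomial time. This gives an estimate of each $f_i(j\mid A_i)$ to within $\eta/2$. If the estimate for some item $j$ is at least $p_j+3\eta/2$, apply Bid to that item. Otherwise apply Lower. In either case the condition of the chosen rule holds.

This completes the proof of the Theorem. ∎

## 5. A by-product: the integrality gap

The configuration LP of [1, 2] maximizes $\sum_{i,S}w_i\,y_{i,S}\ln v_i(S)$ over $y\ge0$. The constraints are $\sum_S y_{i,S}=1$ for each agent $i$, and $\sum_i\sum_{S\ni j}y_{i,S}=1$ for each item $j$. Let $\mathrm{LP}$ be its optimal value.

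**Corollary.** *If $\mathrm{OPT}>0$, then $e^{\mathrm{LP}}\le 2\,\mathrm{OPT}$.*

*Proof.* Take an optimal $y$ and the final state of the auction. Multiply Lemma 1(b) by $y_{i,S}$ and sum over the support of $y$. The constraints give $\sum_{i,S}y_{i,S}\,p(S)=p(M)$ and $\sum_{i,S}y_{i,S}(|S|+1)=m+n$. Hence, by (4),
$$\mathrm{LP}\le\sum_i w_i\ln h_i+p(M)-\tfrac12+\varepsilon\le\ln\big(2\,\mathrm{NSW}(A)\big)+\varepsilon\le\ln(2\,\mathrm{OPT})+\varepsilon.$$
Let $\varepsilon\to0$. ∎
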